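\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Qp}{\mathbb{Q}_p}
\nc{\bbA}{\mathbb{A}} \nc{\bbB}{\mathbb{B}} \nc{\bbZ}{\mathbb{Z}}
\nc{\calE}{\mathcal{E}} \nc{\calF}{\mathcal{F}} \nc{\calM}{\mathcal{M}}
\nc{\calN}{\mathcal{N}} \nc{\calO}{\mathcal{O}} \nc{\calU}{\mathcal{U}}
\nc{\calV}{\mathcal{V}} \nc{\calW}{\mathcal{W}} \nc{\BC}{\mathcal{BC}}
\nc{\frakg}{\mathfrak{g}} \nc{\frakA}{\mathfrak{A}} \nc{\frakJ}{\mathfrak{J}}
\nc{\frakK}{\mathfrak{K}} \nc{\frakL}{\mathfrak{L}} \nc{\frakV}{\mathfrak{V}}
\nc{\ad}{\on{ad}} \nc{\rk}{\on{rk}} \nc{\Spa}{\on{Spa}} \nc{\Spd}{\on{Spd}}
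\nc{\Hom}{\on{Hom}} \nc{\Gr}{\on{Gr}} \nc{\GL}{\on{GL}}
\nc{\Ber}{\mathrm{B}}

\numberwithin{equation}{section}

\begin{document}

\title{On the coherent cohomology of $p$-adic period domains.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cohomology of an algebraic vector bundle on a basic $p$-adic period domain for a simple group lives in a single degree, the $\Qp$-rank of the group, apart from classes coming from the flag variety. This $p$-adic counterpart of Schmid's vanishing theorem also gives the largest dimension of a projective subvariety of the domain and the exact dimension of its complement.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two oldest $p$-adic period domains sit at opposite ends of function theory. Drinfeld's half-space \cite{Dri76} is Stein, while the period domain of Gross--Hopkins \cite{GH94} is a whole projective space. The general theory began with Rapoport--Zink \cite{RZ96}. The image of their period morphism, the admissible locus, was described by Hartl \cite{Har13} and Faltings, and it is now defined for all groups by means of the Fargues--Fontaine curve \cite{SW20, CFS21}. It is cut out of a flag variety by transcendental conditions, and classical points do not distinguish it from the weakly admissible locus. Gleason--Louren\c{c}o \cite{GL22} showed that it is connected, by proving that its complement has positive codimension.

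In this article we locate every basic period domain between the two extremes. Its position is given by one integer, the $\Qp$-rank of the group, and does not depend on the Hodge cocharacter.\\

Let $(G,b,\mu)$ be a local Shimura datum. Thus $G$ is a reductive group over $\Qp$, $\mu$ is a conjugacy class of minuscule cocharacters, and $b\in B(G,\mu)$. We work over $C=\mathbb{C}_p$, with residue field $k$. Let $\calF$ be the flag variety attached to $\mu$, viewed as an adic space over $C$, and let $\omega$ be its canonical bundle. Its points with values in a perfectoid space $S$ over $C$ are the modifications $\calE\dashrightarrow\calE_b$ of type $\mu$ of $G$-bundles on the Fargues--Fontaine curve $X_S$, along the divisor $\infty$ given by $S$. The \emph{period domain} is the open subspace $\calF^a\subseteq\calF$ on which $\calE$ is geometrically trivial. We put
\[
Y=\calF\setminus\calF^a,\qquad d=\dim\calF,\qquad r=\rk G^{\ad}.
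\]
Here $\rk$ is the split rank over $\Qp$. The dimension of $Y$ is its Krull dimension, with $\dim\emptyset=-1$. Every basic period domain is a product of domains of the kind considered in the next statement.

\begin{theorem}\label{mainthm}
Assume that $b$ is basic, that $G^{\ad}$ is simple over $\Qp$ and that $\mu$ is not central.
\begin{enumerate}
\item We have $H^i(\calF^a,\calN)=0$ for $i>r$ and every coherent sheaf $\calN$ on $\calF^a$.
\item For every vector bundle $\calV$ on $\calF$, the map $H^i(\calF,\calV)\to H^i(\calF^a,\calV)$ is bijective for $i<r$ and injective for $i=r$. If $\calV\neq0$ and $\calF^a\neq\calF$, then $H^r(\calF^a,\calV)$ has infinite dimension.
\item A projective subvariety of $\calF$ contained in $\calF^a$ has dimension at most $r$. Every finite subset of $\calF^a(C)$ lies on a smooth such subvariety of pure dimension $r$.
\item We have $\dim Y=d-r-1$. If this number is positive, then $Y$ is connected.
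\end{enumerate}
\end{theorem}

Drinfeld's space has $r=0$ and that of Gross--Hopkins has $r=d$. For an example in between, take $G=\GL_5$ and $b$ of slope $2/5$. Then $\calF$ is a Grassmannian of dimension $6$, all of whose points are weakly admissible. By the theorem, $\calF^a$ contains smooth projective fourfolds but no hypersurface of $\calF$, and $H^4(\calF^a,\calO)$ has infinite dimension.

The model for Theorem \ref{mainthm} is complex analytic. Let $D$ be a flag domain and $s$ the dimension of its maximal compact subvarieties. Schmid \cite{Schm67} proved that coherent cohomology of $D$ vanishes above degree $s$, and that sufficiently negative homogeneous bundles have no cohomology below degree $s$. This underlies the geometric construction of the discrete series. In the $p$-adic setting, coherent cohomology has been studied for Drinfeld's space by Schneider--Teitelbaum \cite{ST02} and Orlik \cite{Orl08}, and for certain line bundles on weakly admissible loci in complete flag varieties by Spenke \cite{Spe23}. These works, like the computations of \'etale cohomology in \cite{DOR10, CDHN21}, treat domains whose complement is a union of Schubert varieties. The set $Y$ has no such description in general. Part (4) shows in particular that $\calF^a=\calF$ if and only if $d=r$, which should be compared with Rapoport's classification \cite{Rap18}.

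Parts (1) and (2) give the following at once.

\begin{corollary}\label{maincorollary}
Keep the assumptions of Theorem \ref{mainthm}.
\begin{enumerate}
\item If a vector bundle $\calV$ on $\calF$ has no cohomology in degrees less than $r$, then $H^i(\calF^a,\calV)=0$ for all $i\neq r$. This applies to the inverse of any ample line bundle.
\item If $G^{\ad}$ is isotropic, then every analytic section of $\calV$ over $\calF^a$ is algebraic, for every vector bundle $\calV$ on $\calF$. In particular $\calO(\calF^a)=C$.
\end{enumerate}
\end{corollary}

A homogeneous bundle as in (1) therefore yields a single representation of the $\sigma$-centralizer $J_b(\Qp)$, as in Schmid's construction.

Without any assumption on the datum we obtain two bounds.

\begin{theorem}\label{generalthm}
Let $(G,b,\mu)$ be any local Shimura datum and put $c=d-\dim Y$.
\begin{enumerate}
\item Coherent cohomology of $\calF^a$ vanishes in degrees greater than $r$, and projective subvarieties contained in $\calF^a$ have dimension at most $r$.
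\item For every vector bundle $\calV$ on $\calF$, the map $H^i(\calF,\calV)\to H^i(\calF^a,\calV)$ is bijective for $i<c-1$ and injective for $i=c-1$.
\item We have $c\leq r+1$.
\end{enumerate}
\end{theorem}

The point of Theorem \ref{mainthm} is that for basic $b$ the two bounds meet. For non-basic $b$ we do not determine the exact cohomological dimension, and we say nothing about non-minuscule $\mu$.\\

The rank enters the proof twice, for unrelated reasons. First, it is the dimension of the Bruhat--Tits building. The building resolves $\calF^a$ by local Shimura varieties in $r+1$ steps, so vanishing above degree $r$ follows once these have no higher coherent cohomology. Hansen and Scholze conjectured that they are Stein \cite[Conjecture 1.10]{Han}. Yang \cite{Yan26} proved this for a family of basic towers for $\GL_n$ with $n$ odd, and Mieda \cite{Mie26} has announced the fully Hodge--Newton decomposable case. We need all adjoint groups, so we construct an exhaustion by affinoids ourselves. As in Yang's argument, we play the Hodge bundle against the period morphism. To measure the distance to the boundary, we evaluate a modification at auxiliary points of the Fargues--Fontaine curve. The values lie in other untilts, but their reductions are functions on a special fiber. We lift them with the help of an ample formal model, an idea taken from Scholze \cite[\S IV.1]{Sch15}.

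Second, the rank controls the codimension of $Y$. We show that every non-basic Newton stratum has codimension at least $r+1$, which sharpens the estimate of \cite{GL22} for basic $b$. The same bound is classical for unstable principal bundles on an elliptic curve, see \cite{FM00} and \cite[Proposition 2.3.11]{Dav19}. Serre duality then turns it into a Hartogs theorem in degrees less than $r$.\\

In \S 2 we bound $\dim Y$ and find projective subvarieties that avoid $Y$. In \S 3 we exhaust local Shimura varieties by affinoids. These two sections are independent, and \S 4 combines them to prove the theorems.

\section{Bounding the non-admissible locus.}

The bundle $\calE$ has trivial Kottwitz invariant at every point of $\calF$. Hence $\calF^a$ is the locus where $\calE$ is semistable, and it depends only on the adjoint datum. \emph{From now on $G$ is adjoint.}

\subsection{Two uses of the dimension}

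The geometric isomorphism class of $\calE$ at a point depends only on the rank one generalization of that point. So $Y$ is the preimage of a compact subset $Y^\Ber$ of the Berkovich space $\calF^\Ber$.

\begin{lemma}\label{lemma-topological}
Abelian sheaves on $Y^\Ber$ have no cohomology in degrees greater than $\dim Y$. Those on $\calF^\Ber$ have none in degrees greater than $d$.
\end{lemma}

\begin{proof}
Pullback along $|\calF|\to\calF^\Ber$ preserves cohomology \cite[Proposition 13.13]{Sch17}, and it takes sheaves supported on $Y^\Ber$ to sheaves supported on $Y$. The cohomological dimension of a spectral space is at most its Krull dimension \cite{Sche92}.
\end{proof}

For a Berkovich point $w$ over $C$, let $t(w)$ be the transcendence degree over $k$ of the residue field of $\mathscr{H}(w)$. Since $\calF$ is proper, the specializations of $y\in\calF^\Ber$ in $\calF$ correspond to the valuation rings of this residue field that contain $k$. Therefore $t(y)\leq\dim Y$ for $y\in Y^\Ber$.

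\begin{lemma}\label{lemma-moving}
Put $e=\dim Y$ and assume that $0\leq e<d$. Let $\Sigma\subset\calF^a(C)$ be finite. There are sections $s_0,\dots,s_e$ of a very ample line bundle $\calO(1)$ on $\calF$ that vanish on $\Sigma$ and have no common zero on $Y$. They can be chosen so that
\[
W=\{s_1=\dots=s_e=0\}\quad\text{and}\quad Z=\{s_0=\dots=s_e=0\}
\]
are smooth of pure codimensions $e$ and $e+1$.
\end{lemma}

\begin{proof}
Choose $\calO(1)$ such that $\mathcal{I}_\Sigma(1)$ is globally generated, and choose a basis of $H^0(\calF,\mathcal{I}_\Sigma(1))$, with $n$ elements. The closed unit polydisc $\bbB$ of dimension $(e+1)n$ then parametrizes tuples $(s_0,\dots,s_e)$. Let $\mathcal{Y}\subset(\calF\times\bbB)^\Ber$ be the compact set of points that lie over $Y^\Ber$ and at which all $s_i$ vanish.

Let $w\in\mathcal{Y}$ lie over $y\in Y^\Ber$. As $y$ is not a base point, $w$ belongs to a linear space of dimension $(e+1)(n-1)$ over $\mathscr{H}(y)$. Thus
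\[
t(w)\leq e+(e+1)(n-1)<(e+1)n,
\]
and $w$ does not map to the Gauss point of $\bbB$. The complement of the image of $\mathcal{Y}$ in $\bbB^\Ber$ is therefore open and non-empty, so its $C$-points are Zariski dense.

It remains to see that the last condition holds for a Zariski general tuple. Away from $\Sigma$ this is Bertini's theorem. At a point of $\Sigma$ the differentials of our sections span the cotangent space, so $e+1\leq d$ general ones are independent.
\end{proof}

\subsection{Ranks of $\sigma$-centralizers}

Let $H$ be a quasi-split adjoint group over $\Qp$, with a Borel subgroup and a maximal torus $T$ in it. Let $\Gamma$ be the absolute Galois group of $\Qp$, let $I$ be the set of $\Gamma$-orbits of simple roots, and put $n=|I|=\rk H$. For $i\in I$ let $\chi_i$ be the sum of the fundamental weights indexed by $i$, so that $\sum_i\chi_i=\rho$.

Let $\beta\in B(H)$ have dominant Newton point $\nu_\beta$, and lift $\kappa(\beta)\in\pi_1(H)_\Gamma$ to $\lambda\in X_*(T)$. We write $f_i(\beta)\in[0,1)$ for the fractional part of $\langle\chi_i,\nu_\beta-\lambda\rangle$. It does not depend on $\lambda$, because $\chi_i$ is $\Gamma$-invariant and integral on coroots. The following formula for the defect goes back to Kottwitz \cite{Kot06} and Hamacher \cite{Ham15}. We recall the proof, since $H$ may be ramified.

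\begin{lemma}\label{lemma-defect}
We have $\#\{i\mid f_i(\beta)\neq0\}=2\sum_i f_i(\beta)=n-\rk J_\beta$.
\end{lemma}

\begin{proof}
By \cite[\S 6]{Kot85}, we can represent $\beta$ by a basic element of the centralizer $M$ of $\nu_\beta$, and $J_\beta$ is an inner form of $M$. Take a generic cocharacter of a maximal split torus of $J_\beta$. Its conjugacy class in $M$ is defined over $\Qp$. As $M$ is quasi-split, after a $\sigma$-conjugation in $M$ it becomes an $M$-dominant cocharacter of $T$ defined over $\Qp$. Its centralizer $L\subseteq M$ is a standard Levi subgroup of $H$. Now $\beta$ is a basic element of $L$, and its $\sigma$-centralizer in $L$ is a minimal Levi subgroup of $J_\beta$.

Let $I_L\subseteq I$ correspond to $L$, so that $\rk J_\beta=n-|I_L|$. Anisotropic adjoint groups over $\Qp$ come from division algebras. Hence $L^{\ad}$ is a product of groups $\on{Res}_{E/\Qp}\on{PGL}_h$, and on each of them the Kottwitz invariant of $\beta$ is a unit $m\in\bbZ/h$.

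Choose $\lambda$ lifting $\kappa_L(\beta)$, and let $\lambda^\diamond$ be its Galois average. Then $\nu_\beta-\lambda^\diamond$ lies in the span of the coroots of $L$. This gives $f_i(\beta)=0$ for $i\notin I_L$. For $i\in I_L$ it allows us to replace $\chi_i$ by the corresponding weight $\chi_i^L$ of $L^{\ad}$, which kills $\nu_\beta$. So $f_i(\beta)\equiv-\langle\chi_i^L,\lambda\rangle$ modulo $\bbZ$. On a factor as above, these numbers are the fractional parts of $jm/h$ for $0<j<h$. There are $h-1$ of them, none is zero, and their sum is $(h-1)/2$.
\end{proof}

\begin{proposition}\label{prop-inequality}
Assume that $H$ is simple over $\Qp$. Let $\beta_0\in B(H)$ be basic, and let $\beta\in B(H)$ be non-basic with $\kappa(\beta)=\kappa(\beta_0)$. Then
\[
\langle2\rho,\nu_\beta\rangle\geq\rk J_{\beta_0}+\rk J_\beta\geq\rk J_{\beta_0}+1.
\]
\end{proposition}

\begin{proof}
The coweight $\nu_\beta$ is dominant, $\Gamma$-invariant and non-zero, so it is non-zero on every geometric simple factor. The inverse of an irreducible Cartan matrix has positive entries, whence $\langle\chi_i,\nu_\beta\rangle>0$ for all $i$. Since $\nu_{\beta_0}=0$, the numbers
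\[
m_i=\langle\chi_i,\nu_\beta\rangle+f_i(\beta_0)-f_i(\beta)
\]
are integers. They satisfy $m_i>-f_i(\beta)$. Thus $m_i\geq0$ for all $i$, and $m_i\geq1$ for the $\rk J_\beta$ indices with $f_i(\beta)=0$. Summing over $i$ and using Lemma \ref{lemma-defect} for both classes, we get
\[
\langle2\rho,\nu_\beta\rangle=2\sum_i m_i+(n-\rk J_\beta)-(n-\rk J_{\beta_0})\geq\rk J_\beta+\rk J_{\beta_0}.
\]
Finally $\rk J_\beta\geq1$, because $\nu_\beta$ spans a split central torus of $J_\beta$.
\end{proof}

\subsection{Newton strata in $\calF$}

\begin{proposition}\label{prop-codimension}
Under the assumptions of Theorem \ref{mainthm}, we have $\dim Y\leq d-r-1$.
\end{proposition}

\begin{proof}
Let $H$ be the quasi-split inner form of $G$. As $G$ is adjoint, we have $G=J_{\beta_0}$ for a basic $\beta_0\in B(H)$. We identify $G$-bundles with $H$-bundles so that the trivial bundle corresponds to $\beta_0$. Then $Y$ is the union of the Newton strata of $\calF$ indexed by the non-basic $\beta\in B(H)$ with $\kappa(\beta)=\kappa(\beta_0)$.

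Since $b$ is basic, such a stratum is empty or has Krull dimension $d-\langle2\rho,\nu_\beta\rangle$. This is \cite[Proposition 4.2.23]{CS17} for the group $J_b$, see also \cite[\S 5]{CFS21}. A chain of specializations stays in one stratum, so Proposition \ref{prop-inequality} gives the claim when $Y\neq\emptyset$.

If $Y=\emptyset$, we have to check that $d\geq r$. In an irreducible root system of rank $l$, each simple root occurs in at least $l$ positive roots. Hence $d$ is at least the rank of a geometric simple factor of $G$, and this is at least $r$.
\end{proof}

\section{Exhausting local Shimura varieties by affinoids.}

Here $b$ is arbitrary and the adjoint group $G$ need not be simple. Let $\calM$ be the diamond over $\Spd C$ of modifications $\alpha\colon\calE_1\dashrightarrow\calE_b$ of type $\mu$. It is a $G(\Qp)$-torsor over $\calF^a$. For a compact open subgroup $K\subset G(\Qp)$, the quotient $\calM/K$ comes from a separated rigid space $\calM_K$, \'etale over $\calF^a$ \cite[\S\S 23--24]{SW20}. We write $\omega$ also for the pullbacks of $\omega$.

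\begin{theorem}\label{thm-exhaustion}
The space $\calM_K$ is the union of affinoid open subspaces $W_0\subseteq W_1\subseteq\cdots$, each of which is a Weierstrass domain in the next. Consequently, coherent sheaves on $\calM_K$ have no higher cohomology.
\end{theorem}

\subsection{Formal models}

Let $V$ be a quasi-compact separated smooth rigid space over $C$, and let $\pi\in C$ be a pseudo-uniformizer. A \emph{model} of $V$ is an admissible formal $\calO_C$-scheme $\frakV$ with generic fiber $V$. It is separated, and we write $\frakV_1$ for its reduction modulo $\pi$. Given finitely many quasi-compact opens of $V$ and finitely many sections of $\calO^+$ on them, there is an admissible blow-up of $\frakV$ on which they come from Zariski opens and regular functions \cite[\S 4]{BL93a}.

\begin{lemma}\label{lemma-gluing}
Let $L$ be a line bundle on $V$ and let $(V_a)$ be a finite cover by quasi-compact opens. For each $a$, let $s_{1a},\dots,s_{ma}\in L(V_a)$ have no common zero. Assume that
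\[
|s_{ia}-s_{ia'}|\leq|\pi|\max_l|s_{la}|\quad\text{on }V_a\cap V_{a'}.
\]
Then every model has an admissible blow-up $\frakV$ on which $L$ extends to a line bundle that is generated by the $s_{ia}$ over $V_a$ and is globally generated on $\frakV_1$.
\end{lemma}

\begin{proof}
Let $V_{ia}\subseteq V_a$ be the locus where $|s_{ia}|=\max_l|s_{la}|$. After a blow-up, these sets come from an open cover $(\frakV_{ia})$ of the model, and the functions $s_{la}/s_{ia}$ on $V_{ia}$ and $(s_{la}-s_{la'})/\pi s_{ia}$ on $V_{ia}\cap V_{a'}$ are regular on the model. Then $s_{la'}/s_{ia}$ and its inverse are regular on $\frakV_{ia}\cap\frakV_{la'}$, which defines the extension. For each $l$ the $s_{la}$ glue modulo $\pi$, and the resulting sections generate.
\end{proof}

\begin{lemma}\label{lemma-lifting}
Let $\frakL$ be a line bundle on a model $\frakV$. Assume that $\frakV_1$ is proper over an affine space over $\calO_C/\pi$ and that $\frakL$ is ample on $\frakV_1$. Then for some $N\geq1$ there are finitely many sections of $\frakL^N$ on $\frakV$ whose non-vanishing loci are affine and cover $\frakV$.
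\end{lemma}

\begin{proof}
Such sections exist on $\frakV_1$ for all sufficiently divisible $N$. They lift to $\frakV$, one power of $\pi$ at a time, provided that $H^1(\frakV_1,\frakL^N)=0$.

The scheme $\frakV_1$ is flat and finitely presented over $\calO_C/\pi$. It therefore descends to a flat scheme over a noetherian subring $R_0$, together with the proper map and the ample bundle. For large $N$, Serre's theorem shows that the alternating \v{C}ech complex of the descended $\frakL^N$ for a finite affine cover is exact in positive degrees. This is a bounded complex of flat $R_0$-modules, so it stays exact in positive degrees after base change to $\calO_C/\pi$.
\end{proof}

\subsection{Sections at infinite level}

Let $\frakg$ be the Lie algebra of $G$, and let $\xi$ generate the maximal ideal of $B_{\mathrm{dR}}^+(C)$. Locally on a perfectoid space over $\calM$, the completion of $\alpha$ at $\infty$ has the form $g_1\mu(\xi)g_2$ with $g_1,g_2\in G(B_{\mathrm{dR}}^+)$. (With the opposite sign convention, read $\mu^{-1}$ for $\mu$.) The weights of $\mu$ on $\frakg_C$ lie in $\{-1,0,1\}$. Hence $\ad\alpha$ has at most a simple pole, and it is a section of the pullback of the vector bundle
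\[
\calW=\Hom(\frakg,\ad\calE_b)(\infty)
\]
on the curve $X=X_{\Spa C}$. The next fact is well known.

\begin{lemma}\label{lemma-omega}
On $\calM$, the line bundle $\omega$ is generated by finitely many global sections $w_i$.
\end{lemma}

\begin{proof}
The image of $\alpha$ in $\calF$ is $\bar g_1P$, where the bar denotes reduction modulo $\xi$ and $P$ has Lie algebra $\frakg_{-1}\oplus\frakg_0$. The reduction of $\xi\cdot\ad\alpha$ is $\ad(\bar g_1)\circ\on{pr}_{-1}\circ\ad(\bar g_2)$. Its image is the nilradical $\ad(\bar g_1)\frakg_{-1}$, which the Killing form identifies with the cotangent space of $\calF$. So $\frakg\otimes\calO$ surjects onto the pullback of $\Omega^1_\calF$, and we take $d$-th exterior powers.
\end{proof}

Choose distinct closed points $y_1,\dots,y_s\neq\infty$ of $X$ such that $\calW'=\calW(-y_1-\dots-y_s)$ has only negative slopes. Their residue fields $C_j$ are untilts of $C^\flat$, and we fix identifications $C_j^\flat=C^\flat$. Choose a basis of a $K$-stable $\bbZ_p$-lattice in $\frakg$, and a basis of the fiber of $\ad\calE_b$ at each $y_j$. For a point of $\calM$ with values in $\Spa(R,R^+)$, the matrix of $\ad\alpha$ at $y_j$ has entries in the untilt $R_j$ of $R^\flat$ over $C_j$. We list all these entries as $x_1,\dots,x_m$, with $x_i\in R_{j(i)}$.

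\begin{lemma}\label{lemma-closed}
The map $(x_i)\colon\calM\to\prod_i(\bbA^1_{C_{j(i)}})^\diamondsuit$, with the product taken over $\Spd C^\flat$, is a closed immersion.
\end{lemma}

\begin{proof}
We use that the Banach--Colmez spaces $\BC(\calO(N))$ for $N>0$ and $\BC(\calW'[1])$ are separated, and that $\BC(\calW')=0$ \cite[Proposition II.2.5]{FS21}. By the cohomology sequence of $\calW'\subset\calW$, the space $\BC(\calW)$ is the kernel of a map from the product in the statement to $\BC(\calW'[1])$. So it is closed in the product.

As $G$ is adjoint, it is a closed subgroup of $\on{SL}(\frakg)$, and thus a closed subscheme of $\on{End}(\frakg)$. Over the affine scheme $X\setminus\infty$, the isomorphisms $\calE_1\to\calE_b$ are therefore cut out of $\Hom(\frakg,\ad\calE_b)$ by finitely many polynomials. For large $N$, each of them defines a map $\BC(\calW)\to\BC(\calO(N\infty))$. Their common zero locus is closed in $\BC(\calW)$, and it parametrizes the modifications $\alpha$ such that $\ad\alpha$ has at most a simple pole. Inside this locus, $\calM$ is the preimage of the closed subsheaf $\Gr_{G,\mu}=\Gr_{G,\leq\mu}$ of the $B_{\mathrm{dR}}^+$-Grassmannian \cite[\S 19.2]{SW20}.
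\end{proof}

Fix a pseudo-uniformizer $\varpi\in C^\flat$, and denote its untilts by $\pi\in C$ and $\pi_j\in C_j$. We choose it so that $\pi^3$ and all $\pi_j^3$ divide $p$. Then
\begin{equation}\label{eq-tilting}
R_j^+/\pi_j^3=R^{\flat+}/\varpi^3=R^+/\pi^3.
\end{equation}
For $n\geq0$, let $\calM(n)\subseteq\calM$ be the locus where $|\pi_{j(i)}^nx_i|\leq1$ for all $i$. These open subsets are $K$-stable and exhaust $\calM$. They are quasi-compact by Lemma \ref{lemma-closed}. For an open subgroup $K'\subseteq K$ we write $\calM_{K'}(n)$ for their images in $\calM_{K'}$.

Bundles on the curve over $\Spa(C',C'^+)$ do not depend on $C'^+$. Hence every geometric point $\Spa(C',\calO_{C'})\to\calM$ extends uniquely to $\Spa(C',C'^+)$, for each open bounded valuation ring $C'^+$ containing $\calO_C$.

\subsection{Descent to finite level}

\begin{proposition}\label{prop-functions}
For each $n$ there are an open normal subgroup $K'\subseteq K$ and functions $h_1,\dots,h_q$ on $\calM_{K'}(n+2)$ with the following properties.
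\begin{enumerate}
\item We have $\max_l|h_l|\leq1$ on $\calM_{K'}(n)$, and $\max_l|h_l|>1$ outside $\calM_{K'}(n+1)$.
\item Every fiber of $h=(h_1,\dots,h_q)$ is contained in an affinoid open subspace.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $V=\calM_K(n+2)$. By \eqref{eq-tilting}, the function $\pi_{j(i)}^{n+2}x_i$ gives a functorial element $z_i\in R^+/\pi^3$ for every $\Spa(R,R^+)$ over $\calM(n+2)$. The quantity
\[
\phi=\max(|\pi|^2,|z_1|,\dots,|z_m|)\leq1
\]
is well defined and $K$-invariant. It equals $|\pi|^2$ on $\calM(n)$, and it exceeds $|\pi|$ outside $\calM(n+1)$.

\emph{Step 1: approximation.} Cover $V$ by finitely many affinoids $V_a$, each of which maps to the $d$-dimensional torus by a composition of rational embeddings and finite \'etale maps. Extracting $p^t$-th roots of the coordinates gives finite \'etale covers $T_{a,t}\to V_a$ of degree $p^{td}$. The tower
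\[
\bigl(T_{a,t}\times_V\calM_{K'}(n+2)\bigr)_{t,K'}
\]
is affinoid perfectoid \cite[Example 4.4, Lemma 4.5]{Sch13}. Its limit $\Spa(R_a,R_a^+)$ maps to $\calM(n+2)$, and $R_a^+$ is the completed union of the rings $\calO^+$ of the layers. So for suitable $t$ and $K'$, independent of $a$, the layer $(t,K')$ carries sections $z_{ia}$ of $\calO^+$ and $w_{ia}$ of $\omega$ such that
\[
z_{ia}\equiv z_i\bmod\pi^3,\qquad|w_{ia}-w_i|\leq|\pi|\max_l|w_l|\qquad\text{on }\Spa(R_a,R_a^+).
\]

Put $V'=\calM_{K'}(n+2)$ and $D=p^{td}$, and let $V_a'\subseteq V'$ be the preimage of $V_a$. Let $z'_{ia}\in\calO^+(V'_a)$ and $w'_{ia}\in\omega^D(V'_a)$ be the norms of $z_{ia}$ and $w_{ia}$. A geometric point of $\calM(n+2)$ over $V_a$, together with any of the $D$ points of $T_{a,t}$ over its image, lifts to $\Spa(R_a,R_a^+)$. So the estimates above hold for each of the $D$ factors of the norms. Multiplying them, we find that at every such point
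\begin{equation}\label{eq-norms}
|z'_{ia}-z_i^D|\leq|\pi|\phi^D,\qquad|w'_{ia}-w_i^D|\leq|\pi|\max_l|w_l|^D,
\end{equation}
for any lift of $z_i$.

\emph{Step 2: an ample model of the trivial bundle.} Take a projective model of $\calF$ on which $\omega^{-1}$ extends to an ample bundle. By the flattening theorem \cite[Theorem 5.2, Corollary 5.3]{BL93b}, the \'etale map $V'\to\calF$ extends to a quasi-finite map from a model $\frakV$ of $V'$ to an admissible blow-up of that model. On an admissible blow-up, a high power of the pullback of an ample bundle becomes ample after tensoring with the exceptional ideal, which is trivial on the generic fiber. Ampleness is also preserved by pullback along separated quasi-finite maps. Hence $\frakV$, and every admissible blow-up of it, carries a line bundle $\frakA$ that is ample modulo $\pi$ and extends $\omega^{-u}$ for some $u\geq1$.

By \eqref{eq-norms}, Lemma \ref{lemma-gluing} applies to the sections $(w'_{ia})_i$ of $\omega^D$ and to the functions $(\pi^{2D},z'_{1a},\dots,z'_{ma})$. After blowing up $\frakV$, we obtain an extension $\frakK$ of $\omega^D$ and an extension $\frakJ$ of $\calO$, both globally generated on $\frakV_1$. Local generators of $\frakJ$ have absolute value $\phi^D$. The bundle
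\[
\frakL=\frakA^D\otimes\frakK^u
\]
extends $\calO$ and is ample on $\frakV_1$. We may also assume that the $z'_{ia}$ and the $(z'_{ia}-z'_{ia'})/\pi$ are regular on the model. The $z'_{ia}$ then glue to a map $g\colon\frakV_1\to\bbA^m_{\calO_C/\pi}$.

\emph{Step 3: the map $g$ is proper.} It is separated and of finite type. Let $Q$ be a reduced irreducible component of $\frakV_1$, and let $A\subseteq k(Q)$ be a valuation ring containing $k$ and the coordinates $g_i$ of $g$. We must show that $A$ has a center on $Q$.

Choose a geometric point $\Spa(C',\calO_{C'})\to\calM(n+2)$ whose image in $V'$ specializes to the generic point of $Q$. Extend $A$ to a valuation ring $A'$ of the residue field of $C'$, and let $C'^+\subseteq\calO_{C'}$ be its preimage. Our point extends to $\Spa(C',C'^+)\to\calM$. By \eqref{eq-norms}, the residue class of $z_i^D$ is $g_i$, so that of $z_i$ lies in $A'$. This means that the extended point still lies in $\calM(n+2)$. Its specialization in $\frakV$ is the desired center.

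\emph{Step 4: the functions.} By quasi-compactness, there is an integer $v\geq1$ such that the absolute value $\lambda$ of a local generator of $\frakL$ satisfies $|\pi|^v\leq\lambda\leq|\pi|^{-v}$. The bundle $\frakJ^{2v}\otimes\frakL$ is ample on $\frakV_1$. Lemma \ref{lemma-lifting} gives sections $h_1,\dots,h_q$ of its $N$-th power. They are functions on $V'$ with
\[
\max_l|h_l|=(\phi^{2vD}\lambda)^N.
\]
The locus where a given $|h_l|$ is maximal is the generic fiber of an affine open of $\frakV$, which proves (2). On $\calM_{K'}(n)$ the maximum is at most $|\pi|^{(4D-1)vN}\leq|\pi|^{(2D+1)vN}$. Outside $\calM_{K'}(n+1)$ it exceeds $|\pi|^{(2D+1)vN}$. Dividing the $h_l$ by $\pi^{(2D+1)vN}$ gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exhaustion}]
Fix $n$, and take $K'$ and $h$ from Proposition \ref{prop-functions}. Let $\gamma=(\gamma_1,\dots,\gamma_t)$ list the coefficients of the characteristic polynomials of the $h_l$ for the finite \'etale map $\calM_{K'}(n+2)\to\calM_K(n+2)$. Let $W_n\subseteq\calM_K(n+2)$ be the preimage of the closed unit polydisc $\bbB^t$ under $\gamma$. A point lies in $W_n$ exactly when all $|h_l|\leq1$ at all points above it. Therefore
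\begin{equation}\label{eq-sandwich}
\calM_K(n)\subseteq W_n\subseteq\calM_K(n+1).
\end{equation}

The map $\gamma\colon W_n\to\bbB^t$ is quasi-compact and separated. A rank one geometric point of $W_n$ extends to $\Spa(C',C'^+)\to\calM_K$ for any $C'^+$ as above. The extension lands in $\calM_K(n+2)$ by \eqref{eq-sandwich}, and hence in $W_n$ if its image under $\gamma$ lies in $\bbB^t$. So $\gamma\colon W_n\to\bbB^t$ is proper.

The preimage in $\calM_{K'}$ of a fiber of $\gamma$ is proper, and $h$ takes finitely many values on it. Each of its connected components is thus closed in an affinoid, and so has dimension $0$. It follows that $\gamma$ is finite and that $W_n$ is affinoid. By \eqref{eq-sandwich}, the $W_n$ cover $\calM_K$ and $W_n\subseteq W_{n+1}\subseteq\calM_K(n+2)$. So $W_n$ is the Weierstrass domain of $W_{n+1}$ defined by $\gamma$. The last assertion is Kiehl's Theorem B for quasi-Stein spaces \cite[Satz 2.4]{Kie67}.
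\end{proof}

\section{The cohomology of $\calF^a$ is concentrated in degree $r$}

We start with the upper bound. Let $\Delta_j$ be the set of $j$-simplices in the barycentric subdivision of the Bruhat--Tits building of $G$. The building is contractible of dimension $r$. The group $G(\Qp)$ acts on $\Delta_j$ with finitely many orbits and compact open stabilizers $K_\tau$, and it preserves the order of the vertices of each simplex.

\begin{proposition}\label{prop-building}
The cohomology of a coherent sheaf $\calN$ on $\calF^a$ is computed by a complex in degrees $0,\dots,r$ of the form
\[
\bigoplus_{\tau\in G(\Qp)\backslash\Delta_0}H^0(\calM_{K_\tau},\calN)\longrightarrow\cdots\longrightarrow\bigoplus_{\tau\in G(\Qp)\backslash\Delta_r}H^0(\calM_{K_\tau},\calN).
\]
\end{proposition}

\begin{proof}
The spaces $\calM\times^{G(\Qp)}\Delta_j=\coprod_\tau\calM_{K_\tau}$ form a semi-simplicial object in the \'etale site of $\calF^a$, with structure maps $q_j$. The geometric stalks of the complex
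\[
0\to q_{r!}\bbZ\to\dots\to q_{0!}\bbZ\to\bbZ\to0
\]
are copies of the augmented chain complex of the building, so the complex is exact. Apply $\on{RHom}(-,\calN)$. \'Etale and analytic cohomology of coherent sheaves agree \cite[Proposition 3.2.5]{dJvdP96}, and Theorem \ref{thm-exhaustion} concludes.
\end{proof}

For the lower bound we use Serre duality in the following form \cite{Chi90, vdP92, Bey97}. Let $U$ be a smooth Stein space of pure dimension $d$ over $C$, and $\calV$ a vector bundle on $U$. Then $H^i_c(U,\calV^\vee\otimes\omega)=0$ for $i\neq d$, and the trace pairing identifies $H^d_c(U,\calV^\vee\otimes\omega)$ with the continuous dual $\calV(U)'$. Traces are compatible with open immersions. We may compute these groups on Berkovich spaces \cite[Proposition 1.3.6]{Ber93}. Sheaves on $\calF^\Ber$ are restricted to $Y^\Ber$ as abelian sheaves.

\begin{proposition}\label{prop-duality}
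Let $\calV$ be a vector bundle on $\calF$. There is a complex $A^\bullet$ of Fr\'echet spaces of countable type, in non-negative degrees, with a long exact sequence
\begin{equation}\label{eq-les}
\cdots\to H^j(A^\bullet)\to H^j(\calF,\calV)\to H^j(\calF^a,\calV)\to H^{j+1}(A^\bullet)\to\cdots
\end{equation}
and whose continuous dual $A'_\bullet$ satisfies $H_j(A'_\bullet)=H^{d-j}(Y^\Ber,\calV^\vee\otimes\omega)$.
\end{proposition}

\begin{proof}
The space $\calF^\Ber$ is second countable, and its Stein opens form a basis that is stable under finite intersections. Choose a countable Stein cover $(U_a)_{a\in\Lambda}$ of $\calF^\Ber$ containing a subfamily $(U_a)_{a\in\Lambda_0}$ whose union is the complement of $Y^\Ber$. For a finite subset $\tau\subseteq\Lambda$, let $\iota_\tau\colon U_\tau\to\calF^\Ber$ be the inclusion of $\bigcap_{a\in\tau}U_a$. Let
\[
A^j=\prod_{|\tau|=j+1,\ \tau\not\subseteq\Lambda_0}\calV(U_\tau)
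\]
be the kernel of the restriction map between the two alternating \v{C}ech complexes. This gives \eqref{eq-les}.

Put $\calU=\calV^\vee\otimes\omega$. Consider the complex of sheaves with $\bigoplus_\tau\iota_{\tau!}\calU$ in degree $-j$, the sum being over the same $\tau$. Its stalk at $x$ is $\calU_x$ tensored with the chain complex of the simplex on $\{a\in\Lambda\mid x\in U_a\}$, relative to the face spanned by the indices in $\Lambda_0$. This face is empty exactly when $x\in Y^\Ber$. So the complex is a resolution of $\calU|_{Y^\Ber}$.

Cohomology on the compact space $\calF^\Ber$ commutes with direct sums, and it has finite amplitude by Lemma \ref{lemma-topological}. By Serre duality, the term of degree $-j$ has cohomology only in degree $d$, equal to $\bigoplus_\tau\calV(U_\tau)'=(A^j)'$, compatibly with the differentials. The claim follows.
\end{proof}

The functional analysis that we need is collected in Lemma \ref{lemma-frechet} below. We write $\partial^j\colon A^j\to A^{j+1}$ for the differentials.

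\begin{proof}[Proof of Theorem \ref{generalthm}]
The vanishing in (1) follows from Proposition \ref{prop-building}. If $Z\subseteq\calF^a$ is projective of dimension $s$, then $H^s(\calF^a,\calO_Z(-N))\neq0$ for large $N$, so $s\leq r$.

For $j<c$ we have $H_j(A'_\bullet)=0$, by Proposition \ref{prop-duality} and Lemma \ref{lemma-topological}. By Lemma \ref{lemma-frechet}(1), the maps $\partial^j$ have closed image for $j<c$. By Lemma \ref{lemma-frechet}(3) we get $H^j(A^\bullet)=0$ for $j<c$, and \eqref{eq-les} gives (2).

For (3) we may assume that $c\geq1$. Then $\calF^a$ contains a projective variety of dimension $c-1$. Indeed, we take $\calF$ if $Y=\emptyset$, and use Lemma \ref{lemma-moving} otherwise. Now apply (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Proposition \ref{prop-codimension} and Theorem \ref{generalthm}(3) give $c=r+1$. So $e=\dim Y$ equals $d-r-1$. Parts (1) and (3) and the first assertions of (2) and (4) now follow from Theorem \ref{generalthm} and Lemma \ref{lemma-moving}. For the rest we may assume that $e\geq0$.

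We have seen that $\partial^j$ has closed image for $j\leq r$. For $j\geq r+2$, part (1) and \eqref{eq-les} give $H^j(A^\bullet)=H^j(\calF,\calV)$, which has finite dimension. By Lemma \ref{lemma-frechet}(2), all differentials therefore have closed image. Hence
\begin{equation}\label{eq-duality}
H^{d-j}(Y^\Ber,\calV^\vee\otimes\omega)=H^j(A^\bullet)'\quad\text{for all }j.
\end{equation}
If $e>0$, then $d\geq r+2$. Taking $\calV=\omega$ and $j=d$, we get $H^0(Y^\Ber,\calO)=C$. So $Y^\Ber$ is connected, and so is $Y$. This finishes (4).

Since $\calV$ is arbitrary, \eqref{eq-duality} also shows that $H^l(Y^\Ber,\calU)$ has finite dimension for $l<e$ and every vector bundle $\calU$ on $\calF$. We claim that $H^e(Y^\Ber,\calU)$ has infinite dimension if $\calU\neq0$.

Take $Z\subset W$ as in Lemma \ref{lemma-moving}. The variety $W$ is smooth and connected of dimension $r+1$, so by (3) it meets $Y^\Ber$. The intersection lies in the affine variety $W\setminus Z$. Algebraic sections of $\calU(e)$ on $W\setminus Z$ form a space of infinite dimension, and they are determined by their germ at any point. Thus $H^0(Y^\Ber,\calU(e)\otimes\calO_W)$ has infinite dimension. On the other hand, the Koszul resolution of $\calO_W$ gives this space a finite filtration whose graded pieces are subquotients of
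\[
H^l(Y^\Ber,\calU(e-l))^{\oplus\binom{e}{l}},\qquad0\leq l\leq e.
\]
The terms with $l<e$ have finite dimension, which proves the claim.

By \eqref{eq-duality}, the space $H^{r+1}(A^\bullet)$ has infinite dimension for $\calV\neq0$. By \eqref{eq-les}, so does $H^r(\calF^a,\calV)$.
\end{proof}

It remains to prove the non-archimedean form of a classical lemma, compare \cite{Ser55}.

\begin{lemma}\label{lemma-frechet}
Let $(A^\bullet,\partial)$ be a complex of Fr\'echet spaces of countable type over $C$.
\begin{enumerate}
\item If $H_j(A'_\bullet)=0$, then $\partial^j$ has closed image.
\item If $H^{j+1}(A^\bullet)$ has finite dimension, then $\partial^j$ has closed image.
\item If $\partial^{j-1}$ and $\partial^j$ have closed image, then $H_j(A'_\bullet)=H^j(A^\bullet)'$, and this space vanishes only if $H^j(A^\bullet)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subspaces and quotients of spaces of countable type are of countable type. In such spaces, continuous functionals extend from subspaces, they separate points if the space is Hausdorff, and weakly bounded sets are bounded \cite[\S\S 4.2, 5.4]{PGS10}.

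In (1), every continuous functional on $B=A^j/\ker\partial^j$ is a cycle of $A'_\bullet$, so it comes from a functional on $A^{j+1}$. A subset of $B$ with bounded image in $A^{j+1}$ is therefore weakly bounded, hence bounded. As $\on{im}\partial^j$ is metrizable, the inverse of $B\to\on{im}\partial^j$ is continuous. So the image is complete, and thus closed.

In (2), let $E$ be a complement of $\on{im}\partial^j$ in $\ker\partial^{j+1}$. It has finite dimension, and the open mapping theorem shows that $B\oplus E\to\ker\partial^{j+1}$ is a homeomorphism.

In (3), the space $H^j(A^\bullet)$ is Fr\'echet, and restriction defines a map $H_j(A'_\bullet)\to H^j(A^\bullet)'$. It is surjective because functionals extend from $\ker\partial^j$ to $A^j$. A functional that kills $\ker\partial^j$ is continuous on $\on{im}\partial^j$ by the open mapping theorem, and it extends to $A^{j+1}$. This proves injectivity. The last assertion holds because functionals separate points.
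\end{proof}

\end{document}
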